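\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{openproblem}{Open Problem}

\newcommand{\F}{\mathbb{F}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\pexp}{\operatorname{exp}}

\title{Exponential Lower Bounds against Circuits over a Fixed Finite Ring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove exponential lower bounds for arithmetic circuits over fixed non-commutative rings. Over the $5\times5$ upper triangular matrices over any field, including $\F_2$, computing the $n\times n$ determinant as a function requires $2^{\Omega(n)}$ ring operations. The circuit may have any depth and degree, and may use all constants of the ring. Over an infinite field, $3\times3$ triangular matrices suffice, and this is optimal. We also classify the finite-dimensional complex algebras over which the determinant has polynomial-size circuits: they are those of PI-exponent at most two. Earlier exponential bounds concerned free algebras. Our main external tool is OpenAI's Euclidean pricing theorem.
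\end{abstract}

\section{Introduction}

An arithmetic circuit over a ring builds its output from inputs and constants by adding and multiplying. A basic problem is to find an explicit function which needs exponentially many such operations. Over infinite fields, super-polynomial bounds have recently been proved \cite{Cla26,OAI26}, but they are only quasi-polynomial. Over $\F_2$, the model is that of Boolean circuits, where even super-linear bounds are unknown.

More can be proved when multiplication does not commute. Nisan \cite{Nis91} showed that the determinant of non-commuting variables needs exponential branching programs. Chien and Sinclair \cite{CS07} extended this from the free algebra to concrete algebras, such as matrix algebras in characteristic zero. Progress on circuits came much later. Chatterjee and Hrube\v{s} \cite{CH23} obtained quadratic bounds for homogeneous circuits, and predicted that bounds without homogeneity would follow. Polynomial bounds were then given in \cite{Raz26a,SW26}. Finally, Liu, Sra and Raz independently proved exponential bounds using OpenAI's techniques (see \cite{Raz26b} for the history). In particular, Raz \cite{Raz26b} showed that the determinant requires circuits of size $2^{\Omega(n)}$ over the free algebra, even as a function.

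A circuit over a fixed ring can be far more powerful, because it may exploit the identities of that ring. The bounds above do not rule this out. If the ring is finite, the degree of the circuit and its coefficients are not even determined by the function it computes. Hence the usual first step, extracting a homogeneous part, is unavailable.

We prove an exponential lower bound over a fixed ring with $2^{15}$ elements, the $5\times5$ upper triangular matrices over $\F_2$. Circuits over this ring can simulate arbitrary Boolean circuits. To our knowledge, this is the first super-polynomial circuit lower bound for an explicit polynomial function over a fixed finite ring. Over infinite fields we determine how much non-commutativity is needed: the determinant is easy over $2\times2$ triangular matrices and exponentially hard over $3\times3$ ones.

The proofs treat the diagonal positions as parties. Each party can compute freely on its own data, but a small circuit can only produce a short sum of products of functions of \emph{two} parties. With five parties, the pairs occurring in a product form non-crossing chords of a pentagon. Cutting along a chord leaves two parties visible from both sides, so a single product need not have small rank across the cut. We show that the pricing method can absorb this overlap. With three parties nothing crosses, and we instead keep track of degrees in small blocks of variables.

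\section{Notation and preliminaries}

Let $\F$ be a field and $A$ a finite-dimensional associative $\F$-algebra with $1$. A \emph{circuit over $A$} is a directed acyclic graph whose input gates carry variables or elements of $A$. Every other gate is a sum or an ordered product of two earlier gates. The \emph{size} is the number of gates. A circuit \emph{computes} a function $A^N\to A$ if its output agrees with the function on every input. We study
\[
 \det\nolimits_n(X)=\sum_{\sigma\in S_n}\sgn(\sigma)\,x_{1,\sigma(1)}x_{2,\sigma(2)}\cdots x_{n,\sigma(n)}
\]
and the permanent $\per_n$, which omits the signs. Expanding along rows and storing the $2^n$ minors gives circuits of size $2^{O(n)}$ for both.

$M_m(\F)$ is the algebra of $m\times m$ matrices, $E_{ij}$ are its matrix units, and $T_m(\F)$ is the subalgebra of upper triangular matrices. We call $A$ \emph{basic} if, as a vector space,
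\[
 A=\F e_1\oplus\dots\oplus\F e_r\oplus J,
\]
where the $e_i$ are orthogonal idempotents summing to $1$, and $J$ is an ideal with $J^t=0$ for some $t$. For example, $T_r(\F)$ is basic, with $e_i=E_{ii}$ and $J$ the strictly upper triangular matrices. A \emph{$3$-chain} is a triple of distinct indices $i,j,l$ with $e_iJe_jJe_l\neq0$.

If $\F$ is algebraically closed, the Wedderburn--Malcev theorem gives $A=B_1\oplus\dots\oplus B_r\oplus J$, where the $B_i$ are full matrix algebras and $J$ is the radical. Let $\pexp(A)$ be the maximum of $\dim B_{i_1}+\dots+\dim B_{i_k}$ over distinct indices with $B_{i_1}JB_{i_2}J\cdots JB_{i_k}\neq0$. In characteristic zero, this is the \emph{PI-exponent} of $A$ \cite{GZ98}.

\paragraph{Euclidean prices}
A \emph{placed tensor} is a tensor over $\F$ together with a point of $\mathbb{R}^2$, called a site, for each of its factors. Several factors may share a site. For a finite set $S\subset\mathbb{R}^2$, let $\delta(S)$ be half the perimeter of its convex hull. Thus
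\[
 \delta(\{a,b\})=\|a-b\|,\qquad
 \delta(\{a,b,c\})=\tfrac12(\|a-b\|+\|b-c\|+\|c-a\|),
\]
and $\delta(S)\le\pi$ if $S$ lies on the unit circle. Let $\Delta_k(q)$ be the tensor $[q]^k\to\F$ which is $1$ when all indices agree and $0$ otherwise. We call $\Delta_2(q)$ a \emph{wire}.

We use the planar case of the following result, in the form stated in \cite[Section 4, Theorems 1 and 2]{Raz26b}.

\begin{theorem}[Euclidean pricing, OpenAI \cite{OAI26}]\label{thm:price}
Over every field, one can assign a real number $H(T)\geq0$ to each non-zero placed tensor, with $H(0)=-\infty$, so that:
\begin{enumerate}
\item $H(T\otimes U)=H(T)+H(U)$.
\item Applying a linear map to the tensor product of the factors at one site does not increase $H$. Adding or deleting a one-dimensional factor does not change $H$.
\item If $\Delta_k(q)$ is placed on a set $S$ of $k$ distinct sites, its price is $\delta(S)\log q$.
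\item If $T_1,\dots,T_N$ have the same format and placement, with set of sites $S$, then
\[ H(T_1+\dots+T_N)\le\max_jH(T_j)+\delta(S)\log N. \]
\end{enumerate}
\end{theorem}

\noindent{\bf Note:} Logarithms are binary. The algebra $A$ is fixed, and constants in $O(\cdot)$ and $\Omega(\cdot)$ may depend on it.

\section{Main results}

Our first theorem holds over all fields, and in particular gives a lower bound over a finite ring.

\begin{theorem}\label{thm:five}
Let $\F$ be any field and let $r\ge5$ be fixed. Every circuit over $T_r(\F)$ computing $\det_n$ or $\per_n$ has size $2^{\Omega(n)}$.
\end{theorem}

A non-commutative circuit for the formal determinant also computes it over $T_5(\F)$. So Theorem~\ref{thm:five} implies the $2^{\Omega(n)}$ bound of \cite{Raz26b} for that polynomial. On the other hand, $\det_n$ over $T_5(\F_2)$ can be computed in polynomial time by an algorithm with access to the individual bits \cite{CHSS11}. Ring operations are therefore exponentially weaker than bit operations for this problem.

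For infinite fields, three diagonal positions are enough.

\begin{theorem}\label{thm:three}
Let $\F$ be infinite and let $A$ be a basic algebra with a $3$-chain, such as $T_3(\F)$. Every circuit over $A$ computing $\det_n$ or $\per_n$ has size $2^{\Omega(n)}$.
\end{theorem}

Theorems~\ref{thm:five} and~\ref{thm:three} are proved in Sections~\ref{sec:five} and~\ref{sec:three}. In Section~\ref{sec:upper}, we show that the hypothesis of Theorem~\ref{thm:three} is necessary for the determinant.

\begin{proposition}\label{prop:upper}
Over any field, if $A$ is a basic algebra without a $3$-chain, such as $T_2(\F)$, then $\det_n$ has circuits over $A$ of size $n^{O(1)}$.
\end{proposition}

This leads to a classification, proved in Section~\ref{sec:class}.

\begin{theorem}\label{thm:class}
Let $\F$ be algebraically closed of characteristic other than two, and let $A$ be a finite-dimensional $\F$-algebra with radical $J$. Then $\det_n$ has polynomial-size circuits over $A$ if and only if $\pexp(A)\le2$. If $A/J$ is commutative and $\pexp(A)\geq3$, the minimum size is $2^{\Theta(n)}$.
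\end{theorem}

For algorithms with access to coordinates, the dividing line is commutativity of $A/J$ \cite{CHSS11,Bla15}. Theorem~\ref{thm:class} shows that for ring operations it lies elsewhere. We also obtain circuit versions of lower bounds of Chien and Sinclair.

\begin{corollary}
Circuits for $\det_n$ or $\per_n$ whose constants lie in $\F$ have size $2^{\Omega(n)}$ over $M_r(\F)$, for every field and every $r\ge5$. If $\F$ is infinite, the same holds over every central simple $\F$-algebra of degree at least three.
\end{corollary}

\begin{proof}
For the first claim, restrict the inputs to $T_r(\F)$. For the second, correctness of the circuit is a polynomial identity in the coordinates of its inputs. It remains true over the algebraic closure $\overline{\F}$, where the algebra becomes $M_r(\overline{\F})$ with $r\ge3$. Now restrict to $T_r(\overline{\F})$.
\end{proof}

\begin{remark}
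With constants from all of $M_r(\F)$, a circuit can extract entries and move them around. That model is equivalent to commutative circuits over $\F$, and to Boolean circuits when $\F=\F_2$. We prove no new bound for it.
\end{remark}

\section{Lower bounds against circuits over triangular matrices}

We begin with the consequence of Theorem~\ref{thm:price} used in both lower bounds.

Let $P$ be a set of $p$ \emph{ends}, matched in pairs. Assign a unit vector $y_i\in\mathbb{R}^2$ to each end so that matched ends receive opposite vectors. For $z\in[q]^P$, let $W(z)=1$ if $z_i=z_{i'}$ for every matched pair $\{i,i'\}$, and $W(z)=0$ otherwise.

Let $0<\gamma<1$. A function $T:[q]^P\to\F$ is \emph{$\gamma$-lopsided} if there is a partition $P=I\cup I'\cup K$ and there are functions $G,G'$ such that
\begin{equation}\label{eq:lop}
 T(z)=G(z_I,z_K)\,G'(z_{I'},z_K)
 \qquad\text{and}\qquad
 \Big\|\sum_{i\in I}y_i-\sum_{i\in I'}y_i\Big\|-|K|\ \ge\ \gamma p .
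\end{equation}
The ends in $K$ are visible to both factors.

\begin{lemma}\label{lem:lop}
If $W$ is a sum of $N$ functions which are $\gamma$-lopsided, possibly with different partitions, then $N\ge q^{\gamma^2p/(2\pi)}$.
\end{lemma}

The proof follows the construction with two auxiliary sites in \cite{OAI26} and \cite[Lemma 5.2]{Raz26b}. What we add is the treatment of $K$.

\begin{proof}
Place index $i$ at $y_i$. Then $W$ is a product of $p/2$ wires of length $2$, so $H(W)=p\log q$.

Let $T$ satisfy (\ref{eq:lop}). Put $b=\sum_{i\in I}y_i-\sum_{i\in I'}y_i$, $w=b/\|b\|$ and $u=\gamma w$. Form the tensor product of
\begin{itemize}
\item a wire between $y_i$ and $u$, for each $i\in I$;
\item a wire between $y_i$ and $-u$, for each $i\in I'$;
\item a copy of $\Delta_3(q)$ on $y_i,u,-u$, for each $i\in K$.
\end{itemize}
The indices at $u$ are copies of $(z_I,z_K)$, and those at $-u$ are copies of $(z_{I'},z_K)$. Applying the linear functionals with coefficients $G$ at $u$ and $G'$ at $-u$ produces $T$. Hence $H(T)$ is at most the price of this product.

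From $\sqrt{1+x}\le1+x/2$ we get $\|y_i\mp u\|\le1\mp\gamma\langle y_i,w\rangle+\gamma^2/2$. It follows that $\delta(\{y_i,u,-u\})\le1+\gamma+\gamma^2/2$. Summing over the ends,
\[
 H(T)\le\Big(p+\frac{p\gamma^2}{2}-\gamma(\|b\|-|K|)\Big)\log q
 \le\Big(p-\frac{p\gamma^2}{2}\Big)\log q .
\]
Item 4 of Theorem~\ref{thm:price} now gives $p\log q\le(p-p\gamma^2/2)\log q+\pi\log N$.
\end{proof}

\subsection{From circuits to products of pair functions}

Let $A$ be basic, with $e_1,\dots,e_r$, $J$ and $t$ as before. Let $R$ be the algebra of all $\F$-valued functions on some set, and let $R_1,\dots,R_r$ be subalgebras containing the constants. We think of $R_i$ as the functions known to party $i$. Let $R_{ij}$ be the subalgebra generated by $R_i$ and $R_j$. A \emph{pair product} is a product of elements of the algebras $R_{ij}$. It is \emph{non-crossing} if it can be written so that no two of its factors use pairs $\{i,j\}$ and $\{i',j'\}$ with $i<i'<j<j'$.

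The next lemma is in the spirit of Makarov's description of bounded languages defined by grammars over $\F_2$ \cite{Mak21}.

\begin{lemma}\label{lem:pairs}
Let $2\le m\le r$. Suppose that $c_i\in e_iJe_{i+1}$, for $i<m$, satisfy $c_1\cdots c_{m-1}\ne0$. Let $M$ be a $\nu\times\nu$ matrix in which each row has all its entries in one of $R_1,\dots,R_m$. Suppose that $n\ge\nu+m-1$ and $\det_n$ has a circuit over $A$ of size $s$. Then $\det M$ is a sum of at most $(2rs)^{2t}$ pair products.

If $A=T_r(\F)$ and $e_i=E_{ii}$, these products are non-crossing and involve only the parties $1,\dots,m$. The same statements hold for the permanent.
\end{lemma}

\begin{proof}
Extend $M$ to an $n\times n$ matrix by an identity block. Call $m-1$ of the new rows \emph{separators}, and give the other new rows to party $m$. Permute rows and columns simultaneously so that the order is: rows of party $1$, a separator, rows of party $2$, a separator, and so on. Multiply each row of party $i$ by $e_i$, and the $i$-th separator by $c_i$. On this input the circuit outputs
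\begin{equation}\label{eq:out}
 (\det M)\,c_1\cdots c_{m-1},
\end{equation}
since $e_ic_i=c_i=c_ie_{i+1}$.

Write the value of a gate $g$ as
\[
 g=\sum_ig_ie_i+\sum_{i,j}g^{ij},\qquad g_i\in R,\quad g^{ij}\in R\otimes e_iJe_j .
\]
At an input gate, $g_i\in R_i$ and $g^{ij}$ is constant. Sum gates act componentwise. At a product gate $g=fh$,
\[
 g_i=f_ih_i,\qquad g^{ij}=f_i\,h^{ij}+h_j\,f^{ij}+\sum_lf^{il}h^{lj}.
\]
Hence $g_i\in R_i$ at every gate. For an input gate $v$, put $\beta_v^{ij}=v^{ij}$. For a product gate $v=fh$, put $\beta_v^{ij}=\sum_lf^{il}h^{lj}$. By induction on the gates,
\begin{equation}\label{eq:lin}
 g^{ij}=\sum_v\rho_v\,\beta_v^{ij}\qquad\text{for some }\rho_v\in R_{ij},
\end{equation}
where $v$ ranges over the input and product gates up to and including $g$.

An \emph{$(i,j)$-term of weight $1$} is an expression $\rho c$, with $\rho\in R_{ij}$ and $c\in e_iJe_j$. An \emph{$(i,j)$-term of weight $k>1$} is an expression $\rho\,\theta\theta'$. Here $\rho\in R_{ij}$, $\theta$ is an $(i,l)$-term, $\theta'$ is an $(l,j)$-term, and the weights of $\theta,\theta'$ sum to $k$. A term of weight $k$ is a pair product times an element of $J^k$, so it vanishes when $k\ge t$.

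Expanding (\ref{eq:lin}) recursively writes $g^{ij}$ as a sum of $(i,j)$-terms. At most $C_{k-1}(rs)^{2k-1}$ of them have weight $k$, where $C_{k-1}\le4^{k-1}$ is the Catalan number. Indeed, there are at most $s$ terms of weight $1$. For $k>1$, induction on the gates bounds their number by
\[
 sr\sum_{a=1}^{k-1}C_{a-1}C_{k-a-1}(rs)^{2k-2}=C_{k-1}(rs)^{2k-1}.
\]
So there are at most $(2rs)^{2t}$ non-zero terms.

For the output gate, $g^{1m}$ equals (\ref{eq:out}). Apply a linear functional on $A$ which maps $c_1\cdots c_{m-1}$ to $1$. This gives the required sum.

In $T_r(\F)$ we have $e_iJe_j=0$ unless $i<j$. A non-zero term thus splits $(i,j)$ into $(i,l)$ and $(l,j)$ with $i<l<j$. Consequently, the pairs in a non-zero $(1,m)$-term lie in $[m]$ and do not cross. The argument for the permanent is identical.
\end{proof}

\subsection{Lower bound over every field}\label{sec:five}

\begin{proof}[Proof of Theorem~\ref{thm:five}]
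Let $k=\lfloor(n-4)/10\rfloor$ and $q=2^k$. Take five parties, indexed modulo $5$, and join each party $j$ to $j+2$ by a wire. There are $p=10$ ends, two owned by each party. We regard the value at an end as a $k$-bit string. Let $R_j$ consist of all functions of the two strings owned by $j$, and put $R_j=\F$ for $5<j\le r$.

The function $W$ is a product of $5k$ equality tests, each between a bit $\alpha$ of one party and a bit $\beta$ of another. Such a test equals
\[
 \det\begin{pmatrix}\alpha&1-\alpha\\ \beta-1&\beta\end{pmatrix}
 =\per\begin{pmatrix}\alpha&1-\alpha\\ 1-\beta&\beta\end{pmatrix}.
\]
So $W$ is the determinant, and also the permanent, of a block diagonal matrix of order $10k$ in which each row is known to one party. Apply Lemma~\ref{lem:pairs} with $m=5$, $t=r$ and $c_i=E_{i,i+1}$. A circuit of size $s$ then expresses $W$ as a sum of at most $(2rs)^{2r}$ non-crossing pair products.

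Identify $\mathbb{R}^2$ with $\mathbb{C}$. Let $\zeta$ be the root of unity of argument $72^\circ$, and let $\lambda=|1-\zeta^2|=2\sin72^\circ$. On the wire between $j$ and $j'$, place the end owned by $j$ at $(\zeta^j-\zeta^{j'})/\lambda$. Matched ends are then opposite unit vectors. The two ends of party $j$ sum to
\[
 \zeta^j(2-\zeta^2-\zeta^{-2})/\lambda=\lambda\zeta^j .
\]

Consider one non-crossing pair product. Non-crossing diagonals of a pentagon touch at most three vertices. Hence some party $a$ is paired only with its neighbours $a\pm1$. Let $I$ be the ends of $a$, let $K$ be the ends of $a\pm1$, and let $I'$ be the ends of $a\pm2$. Collect the factors involving $a$ into $G$ and the others into $G'$. This gives a factorization as in (\ref{eq:lop}), with
\[
 \Big\|\sum_{i\in I}y_i-\sum_{i\in I'}y_i\Big\|-|K|
 =\lambda\,|1-\zeta^2-\zeta^{-2}|-4
 =2\sin72^\circ\,(1+2\cos36^\circ)-4>0.97 .
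\]
Every summand is therefore $0.09$-lopsided. By Lemma~\ref{lem:lop},
\[
 (2rs)^{2r}\ge q^{0.081/(2\pi)}\ge2^{k/80},
\]
and so $s\geq2^{\Omega(n)}$.
\end{proof}

\subsection{Lower bound with three parties}\label{sec:three}

With three parties, any product of equality tests between them is a single pair product of \emph{functions}. Over an infinite field, however, the pair functions in Lemma~\ref{lem:pairs} can be taken to be \emph{polynomials}, and this is a real restriction.

For $h\in[k]$ and $j\in[3]$, let $X_{h,j}$ be a $q\times q$ matrix of distinct commuting variables. We call it a \emph{block} of party $j$. Let $R_j$ be the polynomial ring in the variables of party $j$, and define
\[
 \Phi_k=\prod_{h=1}^k\tr(X_{h,1}X_{h,2}X_{h,3}).
\]

\begin{lemma}\label{lem:triangle}
Let $q=2^{52}$. If $\Phi_k$ is a sum of $N$ products $Q_{12}Q_{23}Q_{13}$ with $Q_{ij}\in R_{ij}$, then $N\ge2^k$.
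\end{lemma}

\begin{proof}
On both sides, take the component which has degree exactly one in each of the $3k$ blocks. This leaves $\Phi_k$ unchanged. Each block occurs in only two of the three factors of a product. So the component of a product is a sum of at most $8^k$ products in which the blocks are partitioned among the three factors, each factor being linear in each of its blocks.

Pass to coefficient tensors. A block contributes two ends, its row index and its column index, so $p=6k$. The coefficient tensor of $\Phi_k$ is $W$, with three wires for each $h$, one between each two parties.

Let $\zeta$ be the root of unity of argument $120^\circ$. On a wire between parties $j$ and $j'$, place the end owned by $j$ at $(\zeta^j-\zeta^{j'})/\sqrt3$. Matched ends are opposite unit vectors, and the two ends of a block of party $j$ sum to $\sqrt3\,\zeta^j$.

In each of our at most $8^kN$ products, some factor contains at least $k$ blocks. Say it has $a$ blocks of party $j$ and $a'$ blocks of party $j'$. Let $I$ be their ends, let $I'=P\setminus I$, and let $K=\emptyset$. Since all the $y_i$ sum to zero,
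\[
 \Big\|\sum_{i\in I}y_i-\sum_{i\in I'}y_i\Big\|
 =2\sqrt3\,|a\zeta^j+a'\zeta^{j'}|
 =2\sqrt3\sqrt{a^2-aa'+a'^2}
 \ge\sqrt3\,(a+a')\ge\sqrt3\,k .
\]
The product is thus $\gamma$-lopsided for $\gamma=1/\sqrt{12}$. Lemma~\ref{lem:lop} gives $8^kN\ge q^{k/(4\pi)}\ge16^k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:three}]
Renumber the idempotents so that $c_1c_2\ne0$ for some $c_1\in e_1Je_2$ and $c_2\in e_2Je_3$. Keep $q=2^{52}$, and put $R_j=\F$ for $j>3$. As $\F$ is infinite, we may identify polynomials with functions.

We first write $\tr(X_1X_2X_3)$ as a determinant. Take a weighted directed graph with vertices $o$, $v_{ab}$ and $v'_{ab}$, for $a,b\in[q]$. Its edges are
\[
 o\xrightarrow{\ X_1[a,b]\ }v_{ab},\qquad
 v_{ab}\xrightarrow{\ X_2[b,c]\ }v'_{ac},\qquad
 v'_{ac}\xrightarrow{\ X_3[c,a]\ }o,
\]
together with a loop of weight $1$ at every vertex except $o$. Each cycle cover consists of one triangle and loops, and so has sign $+1$. Both the determinant and the permanent of the adjacency matrix therefore equal the trace. Each row involves only one party.

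A block diagonal matrix with $k$ such blocks represents $\Phi_k$. Take $k=\lfloor(n-2)/(1+2q^2)\rfloor=\Omega(n)$. Lemma~\ref{lem:pairs} with $m=3$ and Lemma~\ref{lem:triangle} give $(2rs)^{2t}\ge2^k$.
\end{proof}

\section{Upper bounds and the classification}

\subsection{Algebras without a 3-chain}\label{sec:upper}

Below, an \emph{ABP} is a commutative algebraic branching program whose edges carry variables or constants, and \emph{small} means of size $n^{O(1)}$. The commutative determinant has a small ABP \cite{MV97}. A circuit can run an ABP in two sets of variables by multiplying on the left for one set and on the right for the other. Nilpotent elements introduce errors, which we remove one order at a time. This resembles the commutator expansions of Kapranov \cite{Kap98}.

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
Let $v$ range over the $n^2$ matrix positions. Compute all the pieces $x_v^{ij}=e_ix_ve_j$, and expand $\det_n$ using $x_v=\sum_{i,j}x_v^{ij}$.

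In a non-zero product of pieces, the indices form a walk. Pieces with $i\ne j$ lie in $J$, so the walk changes index fewer than $t$ times. It visits at most two indices, since the first visits to three distinct indices would give a $3$-chain. Group the products by the successive indices $i_0,\dots,i_\ell$ of the walk and by the positions $v_1,\dots,v_\ell$ at which it changes index. There are $n^{O(1)}$ groups, so it suffices to compute the sum of one group.

\smallskip\noindent\emph{Setting.}
Take non-commuting variables $a_v,b_v,p_1,\dots,p_\ell$. Let $\mathcal{M}$ be the span of the words $u_0p_1u_1\cdots p_\ell u_\ell$, where $u_h$ is a word in the $a_v$ for even $h$ and in the $b_v$ for odd $h$. The sum of the group is the value of a polynomial $f\in\mathcal{M}$ at
\begin{equation}\label{eq:sub}
 a_v=x_v^{i_0i_0},\qquad b_v=x_v^{i_1i_1},\qquad p_h=x_{v_h}^{i_{h-1}i_h}.
\end{equation}
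If the walk never changes index, we use instead $\ell=1$, $i_1=i_0$ and $f=\det_n(a)\,p_1$, and substitute $p_1=e_{i_0}$. So we may assume $\ell\geq1$.

Let $\alpha_v,\beta_v$ be variables which commute with everything. Let $\tau$ be the substitution $a_v\mapsto\alpha_v+a_v$, $b_v\mapsto\beta_v+b_v$. Write $\tau g=\sum_k\tau_kg$, where $\tau_kg$ has degree $k$ in the letters $a,b$. In (\ref{eq:sub}), each $a_v$ and $b_v$ is a scalar multiple of an idempotent plus an element of $J$. These idempotents are absorbed by the values of the $p_h$. Hence every $g\in\mathcal{M}$ with $\tau_0g=\dots=\tau_{t-1}g=0$ vanishes under (\ref{eq:sub}).

Call $g$ \emph{tame} if the coefficient of each word in $\tau_0g,\dots,\tau_{t-1}g$, a polynomial in $\alpha,\beta$, has a small ABP. There are only $n^{O(1)}$ such words. The polynomial $f$ is tame. Indeed, a word specifies some matrix positions. Its coefficient is either zero or, up to sign, the complementary minor of a matrix each of whose rows consists of $\alpha$'s or of $\beta$'s.

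\smallskip\noindent\emph{Removing one order.}
Let $k<t$, and let $g\in\mathcal{M}$ be tame with $\tau_jg=0$ for $j<k$. We construct a tame $h\in\mathcal{M}$ with a small circuit such that $\tau_j(g-h)=0$ for $j\le k$.

For new commuting variables $\alpha',\beta'$ we have
\[
 (\tau g)(\alpha+\alpha',\beta+\beta';a,b)=(\tau g)(\alpha,\beta;a+\alpha',b+\beta').
\]
Compare the parts of total degree $k$ in $a,b,\alpha',\beta'$. This shows that $\tau_kg$ is unchanged when $a,b$ are replaced by $a+\alpha',b+\beta'$. Consequently
\[
 \tau_kg=\sum_\mu c_\mu(\alpha,\beta)\,w_\mu,
\]
where the $w_\mu$ form a basis of the space of those $w\in\mathcal{M}$ which have degree $k$ in $a,b$ and satisfy $\tau w=w$. There are $n^{O(1)}$ basis elements, each with $n^{O(1)}$ monomials. Each $c_\mu$ is a linear combination of coefficients of $\tau_kg$, and so has a small ABP.

Run this ABP starting from the value $p_1$. Multiply by $a_v$ on the left at an edge labelled $\alpha_v$, and by $b_v$ on the right at an edge labelled $\beta_v$. This is a small circuit for a polynomial $U_\mu$ with $\tau_0U_\mu=c_\mu p_1$. Let $h_\mu\in\mathcal{M}$ be obtained from $w_\mu$ by substituting $U_\mu$ for $p_1$. Since $\tau w_\mu=w_\mu$, the polynomial $\tau h_\mu$ is $w_\mu$ with $\tau U_\mu$ substituted for $p_1$. Thus
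\[
 \tau h_\mu=c_\mu w_\mu+(\text{terms of degree greater than $k$ in $a,b$}).
\]

It remains to check tameness. Consider the span of the words $up_1u'$, with $u$ a word in the $a_v$ and $u'$ a word in the $b_v$, modulo those with $|u|+|u'|\geq t$. It has dimension $n^{O(1)}$. Left multiplication by $\alpha_v+a_v$ and right multiplication by $\beta_v+b_v$ act on it by matrices with entries affine in $\alpha,\beta$. So the coefficients of $\tau_jU_\mu$, for $j<t$, have small ABPs. The coefficients of $\tau_jh_\mu$ are linear combinations of these. Therefore $h=\sum_\mu h_\mu$ is as required.

\smallskip
Starting from $f$, apply this step for $k=0,\dots,t-1$, each time replacing $g$ by $g-h$. As $t$ is constant, all sizes stay polynomial. The final remainder vanishes under (\ref{eq:sub}), so the sum of the polynomials $h$ computes the group.
\end{proof}

\subsection{All finite-dimensional algebras}\label{sec:class}

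\begin{proof}[Proof of Theorem~\ref{thm:class}]
If $A/J$ is commutative, then $A$ is basic, and $\pexp(A)\ge3$ exactly when $A$ has a $3$-chain. This case follows from Theorem~\ref{thm:three}, Proposition~\ref{prop:upper} and the general $2^{O(n)}$ upper bound.

Otherwise $\pexp(A)\ge4$, and $A$ contains a copy of $M_2(\F)$. The determinant over $M_2(\F)$ is known to be as hard as the permanent \cite{CHSS11}. For completeness, we give an algebraic reduction based on the idea of Gentry \cite{Gen14}.

Let $d$ be even, and let $x_{ij}$, for $i,j\in[d]$, be commuting variables. For $b\in\{0,1\}$ put
\[
 U_{ij}(b)=I+bx_{ij}E_{12}\quad(j<d),\qquad U_{id}(b)=(I+bx_{id}E_{12})E_{21}.
\]
Index rows and columns by the pairs $(i,j)$ in lexicographic order. In row $(i,j)$, put $U_{ij}(0)$ on the diagonal, $U_{ij}(1)$ in column $(i+1,j)$ with $i+1$ taken cyclically, and zero elsewhere.

For each $j$, a contributing permutation either fixes all the rows $(\cdot,j)$ or shifts them along a $d$-cycle. Record this choice as $b_j=0$ or $b_j=1$. The upper left entry of the determinant is then
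\[
 \sum_{b\in\{0,1\}^d}(-1)^{b_1+\dots+b_d}\prod_{i=1}^d\sum_{j=1}^db_jx_{ij},
\]
which is the commutative permanent of $(x_{ij})$ by Ryser's formula.

A circuit over $A$ can be simulated coordinatewise with a constant factor overhead. So polynomial-size circuits for $\det_n$ over $A$ would give polynomial-size commutative circuits for the permanent. In characteristic other than two, these do not exist: the permanent is $\mathsf{VNP}$-complete \cite{Val79}, and $\mathsf{VP}\ne\mathsf{VNP}$ over every field \cite{Cla26}.
\end{proof}

The last paragraph is the only place where we use $\mathsf{VP}\ne\mathsf{VNP}$.

\section{Open problems}

Two cases are left unresolved.

\begin{openproblem}
Does $\det_n$ require exponential circuits over $T_3(\F_2)$, or over $T_4(\F_2)$?
\end{openproblem}

\begin{openproblem}
Does $\det_n$ require exponential circuits over $M_2(\mathbb{C})$ when only scalar constants are allowed?
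\end{openproblem}

For Problem 1, the answer is negative over $T_2(\F_2)$ and positive over $T_5(\F_2)$. To handle $T_3(\F_2)$ through Lemma~\ref{lem:pairs}, one would need a version of Lemma~\ref{lem:triangle} for functions. That is a lower bound for three-party number-on-the-forehead protocols with parity acceptance. For Problem 2, Theorem~\ref{thm:class} gives only a super-polynomial bound.

\end{document}
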